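\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\ep}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cO}{\mathcal O}
\newcommand{\mn}[1]{\|#1\|_{*}}
\numberwithin{equation}{section}

\begin{document}

\title{A note on relaminarization for the Navier--Stokes equations:\\ Loss and recovery of global stability as the Reynolds number grows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that uniqueness and global stability of steady viscous flows are not monotone in the Reynolds number. We construct a bounded container in which, for any two disjoint compact sets of positive Reynolds numbers, a single smooth tangential wall velocity has the following effect. On the first set there is one steady flow, and it attracts all solutions. On the second there are at least two, and one of them is linearly unstable. There is no body force, and only the viscosity is varied.

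\vskip 0.3cm
\textit{Keywords: Navier--Stokes equations, critical Reynolds number, global stability, non-uniqueness, steady streaming}
\end{abstract}

\section{Introduction}

We consider a viscous incompressible fluid that fills a smooth bounded domain $\Omega\subset\mathbb R^3$ and is driven only by its wall $\Gamma=\pa\Omega$. The velocity $v$ satisfies
\begin{equation}\label{NS0}
\pa_tv+(v\cdot\nabla)v+\nabla p=\frac1R\Delta v,\qquad \nabla\cdot v=0,\qquad v|_\Gamma=g.
\end{equation}
Here $p$ is the pressure, $R$ is the Reynolds number, and $g$ is a smooth vector field tangent to $\Gamma$, which depends neither on $t$ nor on $R$. For $u(x,t)=Rv(x,Rt)$, and with a rescaled pressure, this becomes
\begin{equation}\label{NS}
\pa_tu+(u\cdot\nabla)u+\nabla p=\Delta u,\qquad \nabla\cdot u=0,\qquad u|_\Gamma=Rg.
\end{equation}
We work with \eqref{NS}, which also makes sense for $R=0$.

Let $V$ be the space of divergence-free fields in $H^1_0(\Omega)$, with norm $\|w\|_V=\|\nabla w\|_2$. We call a steady state $u$ \emph{energy stable} if
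\begin{equation}\label{energy}
\int_\Omega (w\cdot\nabla)u\cdot w\ \ge\ -\frac12\|w\|_V^2\qquad\text{for all }w\in V.
\end{equation}
We say that \eqref{NS} is in the \emph{stable regime} if it has such a steady state. We say that it is in the \emph{unstable regime} if it has at least two steady states, and the linearization at one of them has a nonzero solution $e^{\sigma t}w(x)$ with $\sigma>0$ and $w\in V$.

The stable regime implies global stability, by the argument of Serrin \cite{Se}. Indeed, let $u+w$ be a Leray--Hopf solution, by which we mean a weak solution such that
\[
\|w(t)\|_2^2+2\int_s^t\Big(\|w\|_V^2+\int_\Omega(w\cdot\nabla)u\cdot w\Big)\le\|w(s)\|_2^2
\]
for $s=0$, for almost every $s>0$, and for all $t\ge s$. If $\lambda_1$ is the first Dirichlet eigenvalue of $\Omega$, then \eqref{energy} gives
\[
\|w(t)\|_2^2\le e^{-\lambda_1t}\|w(0)\|_2^2,
\]
however large $w(0)$ is. In particular, $u$ is the only steady state.

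Steady states exist for every $R$ by the work of Leray \cite{Le}, and small values of $R$ are in the stable regime (see \cite{Ga,Te}). Velte \cite{Ve} proved that uniqueness fails at larger $R$ for the flow between rotating cylinders. Yudovich \cite{Yu} gave an example of non-uniqueness in a bounded domain of revolution. The generic structure of the set of steady states was studied by Foias and Temam \cite{FT}.

The classical theory describes the loss of stability by critical Reynolds numbers, one each for energy, global and linear stability \cite{Jo}. This raises a basic question. \emph{If a flow is unique and globally stable at some Reynolds number, must it be so at all smaller ones?} When the laminar profile does not depend on $R$, as in Couette flow, the left side of \eqref{energy} is linear in $R$, so energy stability holds on an interval. That argument covers neither general wall velocities nor global stability beyond the energy method. The issue comes up in current work on Lyapunov functionals. Darrow, Carlson and Goluskin \cite{DCG} point out that the certificates of global stability in \cite{FGC} apply to one Reynolds number at a time, and they impose extra conditions in order to cover all smaller ones.

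Weaker forms of restabilization are known. A Tollmien--Schlichting wave of fixed wavenumber in plane Poiseuille flow grows only in a bounded range of Reynolds numbers \cite{DR}. Linear restabilization of an oscillatory flow past a cylinder by a superposed current was found numerically in \cite{CGG}. Forced periodic flows can be stabilized by adding a large mean flow \cite{CMTZ}, which changes the data rather than the viscosity. For special forces, stability is never lost \cite{Ma}. We know of no earlier example in which uniqueness or global stability, once lost, is recovered by lowering the viscosity alone.

Our main result, Theorem \ref{main}, answers the question in the negative: the two regimes can alternate according to any finite pattern. Theorem \ref{universal} shows that the mechanism is present in every smooth bounded domain. There, the flow driven by one wall velocity can follow any prescribed curve of nondegenerate steady states as $R$ varies. Our wall velocities oscillate rapidly, and we control the flow only on a bounded, though arbitrary, range of $R$. We make no claim about the limit $R\to\infty$, about planar flows, or about the classical Couette and Poiseuille flows.

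Two known ideas enter the proof. The first is steady streaming, in which an oscillatory boundary layer acts on the bulk as an effective slip velocity (see \cite{Ri}). Our oscillations are in space rather than in time. The second is the saturation method of Agrachev and Sarychev \cite{AS} from control theory, in which fast oscillations and the quadratic nonlinearity generate new forcing directions one at a time. We use it to generate powers of $R$.

Section \ref{secmain} derives both theorems from three lemmas. Section \ref{sectech} constructs the wall velocity. The appendices provide the one unstable flow that we need.

\section{The main result}\label{secmain}

\begin{theorem}\label{main}
There is a smooth bounded domain $\Omega\subset\mathbb R^3$ with the following property. For any disjoint compact sets $\cS\subset[0,\infty)$ and $\cU\subset(0,\infty)$, there is a smooth tangential field $g$ on $\Gamma$ such that \eqref{NS} is in the stable regime for every $R\in\cS$ and in the unstable regime for every $R\in\cU$. One can take $\Omega$ to be a round solid torus, or a domain diffeomorphic to a ball.
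\end{theorem}

For example, $\cS=[0,1]\cup\{3,5,\dots,2N+1\}$ and $\cU=\{2,4,\dots,2N\}$ give a flow that loses and recovers global stability at least $N$ times. Normalizing $\max|g|=1$ would multiply both sets by the same constant.

The idea is as follows. Put on the wall two oscillations of frequency $k\gg1$, with amplitudes $\alpha\sqrt k$ and $\beta\sqrt k$. They penetrate to a depth $1/k$, so the layer they create has Reynolds number $O(k^{-1/2})$ and hardly affects \eqref{energy}. Their Reynolds stress nevertheless produces a slip of order $\alpha\beta$. With $\alpha=R$ and $\beta=R^{N-1}$, boundary data of degree $N-1$ in $R$ can therefore imitate data of degree $N$. By iteration, data of the form $Rg$ can imitate any continuous dependence on $R$. We imitate a fluid at rest on $\cS$ and an unstable flow on $\cU$.

We now make the word ``imitate'' precise. Let $\cB$ be the vector space of smooth divergence-free fields on $\overline\Omega$ that are tangent to $\Gamma$. We write $(a\otimes c):\nabla\varphi=a\cdot(c\cdot\nabla)\varphi$. For divergence-free $b\in H^1(\Omega)$, define $F(b)\in V'$ and $A,L(b):V\to V'$ by
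\begin{gather*}
\langle F(b),\varphi\rangle=\int_\Omega(\nabla b-b\otimes b):\nabla\varphi,\qquad
\langle Aw,\varphi\rangle=\int_\Omega\nabla w:\nabla\varphi,\\
\langle L(b)w,\varphi\rangle=-\int_\Omega(b\otimes w+w\otimes b):\nabla\varphi .
\end{gather*}
For $w\in V$ we have
\begin{equation}\label{expand}
F(b+w)=F(b)+Aw+L(b)w+\tfrac12L(w)w,\qquad \langle L(w)w,w\rangle=0,
\end{equation}
and the left side of \eqref{energy} is $\langle L(u)w,w\rangle$. Steady states are the zeros of $F$. Those with smooth tangential boundary values belong to $\cB$, by the standard regularity theory \cite[Chapter IX]{Ga}.

Let $d(x)=\operatorname{dist}(x,\Gamma)$, and define
\[
\mn c=\sup\big\{\|cf\|_2:\ f\in H^1_0(\Omega),\ \|\nabla f\|_2\le1\big\}.
\]
The Cauchy--Schwarz, Sobolev and Hardy inequalities give, respectively,
\begin{equation}\label{mult}
\|L(c)\|_{V\to V'}\le2\mn c,\qquad \mn c\le C\|c\|_3,\qquad \mn c\le C\|d\,c\|_\infty .
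\end{equation}
We compare elements of $\cB$ by the metric
\[
\delta(b,b')=\mn{b-b'}+\|F(b)-F(b')\|_{V'} .
\]
If $\delta(b,b')$ is small, then perturbations of $b$ and of $b'$ obey nearly the same equation, by \eqref{expand}. The boundary values of $b$ and $b'$ may still be far apart.

For $b\in\cB$, the operator $A^{-1}L(b)$ is compact on $V$. We call $b$ \emph{nondegenerate} if $I+A^{-1}L(b)$ is invertible. Its \emph{index} is then $(-1)^m$, where $m$ is the total algebraic multiplicity of the negative real eigenvalues of $I+A^{-1}L(b)$. This number is the Leray--Schauder degree of the operator, and it is locally constant among invertible compact perturbations of $I$ \cite[\S8]{De}.

\begin{lemma}\label{newton}
Let $b\in\cB$ satisfy $\|(A+L(b))^{-1}\|_{V'\to V}\le M$. Suppose that $\eta=\|F(b)\|_{V'}$ is small enough, depending only on $M$ and on a bound for the diameter of $\Omega$. Then there is $w\in V$ with $\|w\|_V\le2M\eta$ such that $b+w$ is a nondegenerate steady state with the same index as $b$.
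\end{lemma}

\begin{proof}
By \eqref{mult}, $\|L(w)\|_{V\to V'}\le C\|w\|_V$. For small $\eta$, the map
\[
w\mapsto-(A+L(b))^{-1}\big(F(b)+\tfrac12L(w)w\big)
\]
is therefore a contraction of the ball $\|w\|_V\le2M\eta$. Its fixed point satisfies $F(b+w)=0$. The operators $A+L(b)+tL(w)$ are invertible for $t\in[0,1]$, so the index does not change.
\end{proof}

The next lemma is the core of the argument. It is proved in Section \ref{sectech}.

\begin{lemma}\label{imitate}
Let $\Omega\subset\mathbb R^3$ be any smooth bounded domain, and let $\cK\subset[0,\infty)$ be a compact set containing $0$. Let $R\mapsto u_R\in\cB$ be continuous on $\cK$ in the $H^1$ norm, with $u_0=0$. For every $\ep>0$ there are a smooth tangential field $g$ and fields $b_R\in\cB$ such that
\[
b_R|_\Gamma=Rg\qquad\text{and}\qquad\delta(b_R,u_R)\le\ep\qquad\text{for all }R\in\cK .
\]
\end{lemma}

The last lemma is a version of the classical centrifugal instability of \cite{Ve,Yu}. We need it in a form that survives perturbations with no symmetry, and we prove it in Appendix \ref{appA}.

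\begin{lemma}\label{saddle}
There is a round solid torus that carries a nondegenerate steady state $u^\circ\in\cB$ of index $-1$. The same is true of some smooth bounded domain diffeomorphic to a ball.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\Omega$ and $u^\circ$ from Lemma \ref{saddle}. On $\cK=\{0\}\cup\cS\cup\cU$, put $u_R=u^\circ$ if $R\in\cU$ and $u_R=0$ otherwise. This is a continuous family of nondegenerate steady states. Let $M$ bound the norms of $(A+L(u_R))^{-1}$, and let $g,b_R$ be given by Lemma \ref{imitate} with $\ep\le1/(4M)$. Then
\[
\|F(b_R)\|_{V'}\le\ep,\qquad\|L(b_R)-L(u_R)\|_{V\to V'}\le2\ep .
\]
So $b_R$ is nondegenerate, has the index of $u_R$, and satisfies $\|(A+L(b_R))^{-1}\|\le2M$. For small $\ep$, Lemma \ref{newton} gives nondegenerate steady states $\tilde u_R$, again with the index of $u_R$, such that
\begin{equation}\label{close}
\tilde u_R|_\Gamma=Rg,\qquad\mn{\tilde u_R-u_R}\le C\ep\qquad(R\in\cK).
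\end{equation}
The constant $C$ does not depend on $\ep$, and we require $C\ep\le1/4$.

If $R\in\cS$, then $\mn{\tilde u_R}\le1/4$. By \eqref{mult}, $\tilde u_R$ is energy stable.

Now let $R\in\cU$, so that $u=\tilde u_R$ has index $-1$. The field $Rg$ has zero flux through each component of $\Gamma$. By Hopf's lemma \cite[Chapter II, \S1]{Te}, it therefore has a divergence-free extension $b\in H^1$ with $|\langle L(b)w,w\rangle|\le\frac12\|w\|_V^2$ on $V$. Consider the compact perturbations of the identity
\[
w\mapsto w+tA^{-1}\big(F(b)+L(b)w+\tfrac12L(w)w\big),\qquad t\in[0,1].
\]
Testing with $w$ shows that all their zeros satisfy $\|w\|_V\le2\|F(b)\|_{V'}$. Hence the map $w\mapsto A^{-1}F(b+w)$, which corresponds to $t=1$, has degree $1$ on large balls. Its zero $u-b$ is isolated and has local degree $-1$. So it has another zero, which gives a second steady state.

It remains to find a growing mode. For $\sigma\ge0$, the operators $(A+\sigma)^{-1}L(u)$ are compact on $V$ and depend continuously on $\sigma$. Since $u$ is smooth, $L(u)$ is bounded from $V$ to $L^2$, so their norms are $O(\sigma^{-1/2})$ as $\sigma\to\infty$. Thus $I+(A+\sigma)^{-1}L(u)$ has degree $-1$ at $\sigma=0$ and degree $1$ for large $\sigma$. It must have a kernel for some $\sigma>0$. A nonzero $w$ in this kernel satisfies $\sigma w+Aw+L(u)w=0$, so $e^{\sigma t}w$ solves the linearized equation.
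\end{proof}

The conclusion persists under small smooth tangential perturbations $h$ of $g$. Indeed, adding to $b_R$ the Stokes flow with boundary values $Rh$ moves it only slightly in the metric $\delta$.

The same argument gives more. To derive \eqref{close}, we used only that the $u_R$ are steady states and that the operators $(A+L(u_R))^{-1}$ are uniformly bounded. This bound holds, in any domain, for every continuous family of nondegenerate steady states on a compact subset of $(0,\infty)$. We can also adjoin $u_0=0$ to such a family. Finally, taking $f=d$ in the definition of $\mn\cdot$ gives $\|d\,c\|_2\le|\Omega|^{1/2}\mn c$. This establishes our second theorem.

\begin{theorem}\label{universal}
Let $\Omega\subset\mathbb R^3$ be any smooth bounded domain, and let $\cK\subset(0,\infty)$ be compact. Let $u_R\in\cB$, $R\in\cK$, be an $H^1$-continuous family of nondegenerate steady states, with no relation imposed between their boundary values. For every $\ep>0$ there is one smooth tangential field $g$ such that, for every $R\in\cK$, problem \eqref{NS} has a nondegenerate steady state $\tilde u_R$ with the index of $u_R$ and with
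\[
\mn{\tilde u_R-u_R}+\|d\,(\tilde u_R-u_R)\|_2\le\ep .
\]
\end{theorem}

For instance, let $\Omega$ be the unit ball and $u_R=\omega(R)\times x$, where $\omega:\cK\to\mathbb R^3$ is any continuous function. Then $\langle L(u_R)w,w\rangle=0$, so $u_R$ is nondegenerate, and $\tilde u_R$ is energy stable if $\ep\le1/4$. The flow is thus globally stable on all of $\cK$. Away from the wall it is close to a rigid rotation, whose axis and speed depend on the Reynolds number in any prescribed continuous way.

\section{Technical details of the construction of the wall velocity}\label{sectech}

In this section $\Omega$ is any smooth bounded domain, and $n=\nabla d$ is the inward unit normal near $\Gamma$. A \emph{polynomial family} is a polynomial in $R$ with coefficients in $\cB$. A tangential field is \emph{elementary} if it has the form
\[
s=\chi\,n\times\nabla_\Gamma\xi,
\]
where $\xi$ is a smooth function without critical points on an open set $O\subset\Gamma$, and $\chi\in C_c^\infty(O)$. Using local coordinates and a partition of unity, one writes every smooth tangential field as a finite sum of elementary ones.

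\begin{lemma}\label{stream}
Let $b$ be a polynomial family, $s$ an elementary field, and $\alpha,\beta$ real polynomials in $R$. For $k\ge1$ there are polynomial families $b_k$ and smooth tangential fields $p_k,q_k$, the latter independent of $R$, such that
\begin{equation}\label{trace}
b_k=b-\alpha\beta s+\alpha p_k+\beta q_k\qquad\text{on }\Gamma,
\end{equation}
and $\delta(b_k,b)\to0$ as $k\to\infty$, uniformly for $R$ in compact sets.
\end{lemma}

\begin{proof}
All fields constructed below are polynomials in $R$, with degrees bounded independently of $k$. The same is then true of $F(b_k)-F(b)$. By Lagrange interpolation, it suffices to prove the convergence for each fixed $R$. Constants may depend on $R$, $b$, $s$, $\alpha$ and $\beta$, but not on $k$.

\medskip\noindent\emph{Step 1: the oscillating layer.}
On $O$ define
\[
\kappa=|\nabla_\Gamma\xi|,\qquad e_1=\kappa^{-1}\nabla_\Gamma\xi,\qquad e_2=n\times e_1,
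\]
so that $s=\chi\kappa e_2$. Choose $\chi_0\in C_c^\infty(O)$ equal to $1$ on the support of $\chi$. Extend all these objects, as well as $\xi$ and $\chi$, to be constant along normals in a thin collar $\{d\le d_0\}$. Let $\zeta=\zeta(d)$ be a smooth cutoff that equals $1$ near $d=0$ and vanishes for $d\ge d_0/2$. Put
\[
a_1=\alpha\zeta\chi_0,\qquad a_2=8\beta\zeta\kappa^2\chi,\qquad X=k\xi,\qquad Y=k\kappa d,
\]
and
\[
U_k=k^{-1/2}\operatorname{curl}\Big(\kappa^{-1}e^{-Y}\cos X\,(a_2n-a_1Ye_2)\Big).
\]
The vector potential is normal to $\Gamma$ on $\Gamma$, so its curl is tangent there, and $U_k\in\cB$. Since $U_k$ is linear in $(\alpha,\beta)$, we can define $p_k,q_k$ by $U_k|_\Gamma=\alpha p_k+\beta q_k$.

Write $\cO_m$ for any finite sum of terms $k^{m'}a(x)Y^je^{-Y}\cos X$ and $k^{m'}a(x)Y^je^{-Y}\sin X$. Here $m'\le m$, $j\ge0$, and $a$ is smooth, independent of $k$, and supported in the support of $\zeta\chi_0$. Then $|\cO_m|\le Ck^me^{-ckd}$ for some $c>0$. The field $\nabla\xi-\kappa e_1$ vanishes on $\Gamma$, and $kd=Y/\kappa$. Hence
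\[
\nabla X=k\kappa e_1+Yr_1,\qquad\nabla Y=k\kappa n+Yr_2,
\]
with $r_1,r_2$ smooth and independent of $k$. So $\nabla$ acts on these sums as $k\kappa(e_1\pa_X+n\pa_Y)$, up to an operator that maps $\cO_m$ to $\cO_m$. Using $e_1\times e_2=n$, $n\times e_2=-e_1$ and $e_1\times n=-e_2$, we find $U_k=k^{1/2}W+\cO_{-1/2}$, where
\begin{equation}\label{W}
W=a_1e^{-Y}\big((1-Y)\cos X\,e_1+Y\sin X\,n\big)+a_2e^{-Y}\sin X\,e_2 .
\end{equation}
This profile solves the Stokes system in the fast variables:
\[
(\pa_X^2+\pa_Y^2)W=(e_1\pa_X+n\pa_Y)P,\qquad P=2a_1e^{-Y}\sin X .
\]
The terms of order $k^{5/2}$ therefore cancel in
\[
E_k=-\Delta U_k+\nabla(k^{3/2}\kappa P),
\]
and $E_k=\cO_{3/2}$. We have obtained
\begin{equation}\label{point}
|U_k|\le Ck^{1/2}e^{-ckd},\qquad|E_k|\le Ck^{3/2}e^{-ckd}.
\end{equation}
By integration and \eqref{mult}, it follows that
\begin{equation}\label{norms}
\|U_k\|_2\le C,\qquad\|U_k\|_4^2\le Ck^{1/2},\qquad\mn{U_k}\le Ck^{-1/2},\qquad\|d\,E_k\|_2\le C .
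\end{equation}

\medskip\noindent\emph{Step 2: the streaming flow.}
Let $M_k\in V$ solve the Stokes problem
\begin{equation}\label{M}
\int_\Omega\nabla M_k:\nabla\varphi=\int_\Omega U_k\otimes U_k:\nabla\varphi\qquad(\varphi\in V).
\end{equation}
Then $M_k$ is smooth, and $\|M_k\|_V\le Ck^{1/2}$ by \eqref{norms}. Let $m\in\cB$ be the unforced Stokes flow with boundary values $\alpha\beta s$. We claim that
\begin{equation}\label{claim}
\|M_k-m\|_4\to0 .
\end{equation}

Define on $\Gamma$ the matrix field
\[
\Sigma=\frac1{2\pi\kappa}\int_0^\infty\!\!\int_0^{2\pi}W\otimes W\,dX\,dY,
\]
extended by zero outside $O$. By \eqref{W}, the tangential part of $\Sigma n$ is
\begin{equation}\label{slip}
\frac{a_1a_2}{2\kappa}\Big(\int_0^\infty Ye^{-2Y}dY\Big)e_2=\frac{a_1a_2}{8\kappa}\,e_2=\alpha\beta s .
\end{equation}
For matrix fields $H$ on $\Omega$, put
\[
\ell_k(H)=\int_\Omega U_k\otimes U_k:H-\int_\Gamma\Sigma:H .
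\]
If $H$ is smooth, then $\ell_k(H)\to0$. To see this, write $U_k\otimes U_k=kW\otimes W+O(e^{-ckd})$ and substitute $d=Y/(k\kappa)$ in the normal integral. The terms containing $\cos2k\xi$ or $\sin2k\xi$ tend to zero by the Riemann--Lebesgue lemma, since $\xi$ has no critical points. The remaining terms converge to $\int_\Gamma\Sigma:H$.

By \eqref{point} and the trace theorem, which applies because $7/8>3/4$, we also have
\[
|\ell_k(H)|\le C\sup_{0\le t\le d_0}\int_{\{d=t\}}|H|\le C\|H\|_{W^{7/8,4/3}(\Omega)} .
\]
So $\ell_k\to0$ uniformly on compact subsets of $W^{7/8,4/3}(\Omega)$, and hence on bounded subsets of $W^{1,4/3}(\Omega)$.

Now let $G$ be a smooth vector field, and let $\Phi\in V$ solve $-\Delta\Phi+\nabla q=G$. Cattabriga's estimate \cite{Ca} gives $\|\Phi\|_{W^{2,4/3}}\le C\|G\|_{4/3}$. On $\Gamma$ the tangential derivatives of $\Phi$ vanish, and $n\cdot\pa_n\Phi=0$ because $\Phi$ is divergence-free. Thus $\Sigma:\nabla\Phi=\alpha\beta s\cdot\pa_n\Phi$ on $\Gamma$, by \eqref{slip}. Integrating by parts, and recalling that $n$ points inward, we get
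\[
\int_\Omega m\cdot G=\int_\Gamma\alpha\beta s\cdot\pa_n\Phi,\qquad
\int_\Omega M_k\cdot G=\int_\Omega U_k\otimes U_k:\nabla\Phi .
\]
Therefore $\int_\Omega(M_k-m)\cdot G=\ell_k(\nabla\Phi)$, which tends to zero uniformly for $\|G\|_{4/3}\le1$. This proves \eqref{claim}.

\medskip\noindent\emph{Step 3: the last correction.}
Put $c_k=b+M_k-m$, so that $c_k\to b$ in $L^4$. Let $Z_k\in V$ be the smooth solution of
\begin{equation}\label{Z}
\int_\Omega\nabla Z_k:\nabla\varphi=-\int_\Omega E_k\cdot\varphi+\int_\Omega(U_k\otimes c_k+c_k\otimes U_k):\nabla\varphi\qquad(\varphi\in V).
\end{equation}
The right side is bounded in $V'$. Indeed, Hardy's inequality and \eqref{norms} give
\begin{gather*}
\Big|\int_\Omega E_k\cdot\varphi\Big|\le C\|d\,E_k\|_2\|\varphi\|_V\le C\|\varphi\|_V,\\
\|U_k\otimes c_k\|_2\le\|U_k\|_2\|b-m\|_\infty+\mn{U_k}\|M_k\|_V\le C .
\end{gather*}
By \eqref{point}, the right side of \eqref{Z} tends to zero for smooth, compactly supported $\varphi\in V$. Such fields are dense in $V$. Hence $Z_k\to0$ weakly in $V$, and so strongly in $L^4$.

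We define
\[
b_k=U_k+c_k+Z_k .
\]
This field belongs to $\cB$ and satisfies \eqref{trace}. Moreover,
\[
\mn{b_k-b}\le\mn{U_k}+C\|c_k+Z_k-b\|_3\to0 .
\]
For $\varphi\in V$ we have $\int\nabla U_k:\nabla\varphi=\int E_k\cdot\varphi$ and $\int\nabla m:\nabla\varphi=0$. Together with \eqref{M} and \eqref{Z}, this gives
\[
\langle F(b_k)-F(b),\varphi\rangle=-\int_\Omega\Big(U_k\otimes Z_k+Z_k\otimes U_k+(c_k+Z_k)\otimes(c_k+Z_k)-b\otimes b\Big):\nabla\varphi .
\]
The first two terms in the bracket have $L^2$ norm at most $\mn{U_k}\|Z_k\|_V\le Ck^{-1/2}$. The rest tends to zero in $L^2$, since $c_k+Z_k\to b$ in $L^4$. Thus $\delta(b_k,b)\to0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{imitate}]
By a partition of unity on $\cK$ and the Weierstrass theorem, $u_R$ can be approximated in $H^1$, uniformly on $\cK$, by polynomial families. Since $u_0=0$, we may subtract their constant terms. The approximation then also holds uniformly in the metric $\delta$, because $F$ is Lipschitz on bounded subsets of $H^1$.

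Let $\mathcal P_N$ be the set of polynomial families whose \emph{boundary values} have the form $\sum_{j=1}^NR^jh_j$. We place no restriction on their degree inside $\Omega$. We have just approximated $u_R$ by an element of some $\mathcal P_N$, and we need an element of $\mathcal P_1$. By the triangle inequality, it suffices to approximate each $b\in\mathcal P_N$, $N\ge2$, by elements of $\mathcal P_{N-1}$.

Write $h_N=s_1+\dots+s_l$ with each $s_i$ elementary. Apply Lemma \ref{stream} with $s=s_1$, $\alpha=R$ and $\beta=R^{N-1}$, and fix a large $k$. By \eqref{trace}, this removes $R^Ns_1$ from the boundary values and adds terms of degrees $1$ and $N-1$. Apply the lemma to the resulting family with $s=s_2$, and continue in this way. After $l$ steps we are in $\mathcal P_{N-1}$. Each frequency is chosen after the previous family has been fixed, so the total error can be made arbitrarily small.
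\end{proof}

\appendix

\section{A steady state of index $-1$}\label{appA}

\begin{proof}[Proof of Lemma \ref{saddle}]
\emph{The solid torus.} In cylindrical coordinates $(r,\theta,z)$, and for $\rho>2$, let
\[
\Omega_\rho=\{(r-\rho)^2+z^2<1\},\qquad u_*=r\,\omega(r)e_\theta,\qquad\omega(r)=\frac{\rho^2}{r^2}-\frac12 .
\]
This Couette flow is harmonic and tangent to the boundary, and $(u_*\cdot\nabla)u_*$ is a gradient. So $\tau u_*$ is a steady state for every $\tau\in\mathbb R$. Its index is that of $I-\tau T$, where $T=-A^{-1}L(u_*)$.

The operator $T$ commutes with rotations about the axis, so it preserves the subspace $V_0\subset V$ of axisymmetric fields. For $w\in V_0$,
\[
(u_*\cdot\nabla)w+(w\cdot\nabla)u_*=-2\omega w_\theta e_r+(2\omega+r\omega')w_re_\theta=-2\omega w_\theta e_r-w_re_\theta,
\]
and $2\omega=1+O(1/\rho)$ in $\Omega_\rho$. Let $D$ be the unit disc in the variables $x=r-\rho$ and $z$. The formula
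\[
w=\frac\rho r\,(\pa_z\psi\,e_r-\pa_x\psi\,e_z)+\vartheta e_\theta
\]
identifies $V_0$ with the space $\mathcal H=H^2_0(D)\times H^1_0(D)$ of pairs $(\psi,\vartheta)$. As $\rho\to\infty$,
\begin{align*}
\frac1{2\pi\rho}\langle Aw,\tilde w\rangle&\to\int_D\big(\Delta\psi\,\Delta\tilde\psi+\nabla\vartheta\cdot\nabla\tilde\vartheta\big),\\
-\frac1{2\pi\rho}\langle L(u_*)w,\tilde w\rangle&\to\int_D\big(\vartheta\,\pa_z\tilde\psi+\tilde\vartheta\,\pa_z\psi\big),
\end{align*}
with errors $O(1/\rho)$ in the norm of bilinear forms on $\mathcal H$. We take the first limit as the inner product of $\mathcal H$. Then $T|_{V_0}$ converges in norm to the compact self-adjoint operator $T_\infty$ defined by the second limit. This is the classical analogy between the Taylor and B\'enard problems \cite{Je}.

We show in Appendix \ref{appB} that the largest eigenvalue of $T_\infty$ is positive and simple. So for a large $\rho$, which we now fix, $T|_{V_0}$ has exactly one nearby eigenvalue $\mu$, and it is algebraically simple. It is real and positive, because non-real eigenvalues come in conjugate pairs.

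Let $E\subset V$ be the real generalized eigenspace of $T$ for $\mu$. The rotation group acts on the finite-dimensional space $E$, and its fixed subspace $E\cap V_0$ is a line. The nontrivial irreducible real representations of the circle are two-dimensional, so $\dim E$ is odd. Since $\mu$ is isolated, $I-\tau T$ is invertible for $\tau\ne1/\mu$ close to $1/\mu$, and its index changes sign at $1/\mu$. We take $u^\circ=\tau u_*$, with $\tau$ on the side where the index is $-1$.

\medskip\noindent\emph{Closing the hole.} Span the hole of $\Omega_\rho$ by a thin flat layer, and smooth the junction. This gives smooth domains of revolution $\Omega^j\supset\Omega_\rho$, diffeomorphic to a ball and contained in a fixed ball $B$, with $|\Omega^j\setminus\Omega_\rho|\to0$. Let $b=\chi(r)u^\circ$, where $\chi$ is smooth, vanishes near $r=0$, and equals $1$ for $r\ge1$. Then $b\in\cB(\Omega^j)$, and $(b\cdot\nabla)b$ is still a gradient. The field $\Delta b$ is bounded and vanishes in $\Omega_\rho$. Hence $\|F(b)\|_{V(\Omega^j)'}\to0$.

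Extending by zero, regard $V(\Omega_\rho)\subset V(\Omega^j)$ as subspaces of $V(B)$, with orthogonal projections $\Pi$ and $\Pi_j$. Any weak limit point of $\Pi_jw$ vanishes almost everywhere outside $\Omega_\rho$. It therefore lies in $V(\Omega_\rho)$, and so equals $\Pi w$. Since $\|\Pi_jw\|^2=(\Pi_jw,w)$, it follows that $\Pi_j\to\Pi$ strongly.

The operator $Q=A^{-1}L(b)$, formed on $B$, is compact. Thus $I+\Pi_jQ\Pi_j\to I+\Pi Q\Pi$ in norm. These operators are the linearizations at $b$ in $\Omega^j$ and in $\Omega_\rho$, extended by the identity on the orthogonal complements. So for large $j$, the field $b$ is nondegenerate in $\Omega^j$ and has index $-1$, and the inverses are uniformly bounded. Lemma \ref{newton} now gives the required steady state in $\Omega^j$.
\end{proof}

\section{Simplicity of the largest eigenvalue of $T_\infty$}\label{appB}

The Rayleigh quotient of $T_\infty$ is
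\[
\frac{2\int_D\vartheta\,\pa_z\psi}{\|\Delta\psi\|_2^2+\|\nabla\vartheta\|_2^2}.
\]
Let $\mu_1\ge\mu_2$ be its two largest eigenvalues, counted with multiplicity. We show that $\mu_1>1/21\ge\mu_2$.

\medskip\noindent\emph{The lower bound for $\mu_1$.} Let $t=x^2+z^2$ and $\psi=(1-t)^2(2-t)$. Then $\Delta\psi=-4(9t^2-16t+5)$, the mean of $\psi$ over $D$ is $7/12$, and
\[
\|\Delta\psi\|_2^2=\frac{1088}{15}\pi,\qquad\Big\|\psi-\frac7{12}\Big\|_2^2=\Big(\frac{71}{105}-\frac{49}{144}\Big)\pi=\frac{1693}{5040}\pi .
\]
Let $\phi$ be a smooth radial solution of $\Delta\phi=\psi-7/12$. Its gradient vanishes on $\pa D$. So $\vartheta=-\pa_z\phi$ belongs to $H^1_0(D)$, and $-\Delta\vartheta=\pa_z\psi$. By radial symmetry and integration by parts,
\[
\int_D\vartheta\,\pa_z\psi=\|\nabla\vartheta\|_2^2=\frac12\|\nabla^2\phi\|_2^2=\frac12\|\Delta\phi\|_2^2=\frac{1693}{10080}\pi .
\]
Rescaling $\vartheta$ so that the two terms in the denominator are equal, we obtain
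\[
\mu_1^2\ge\frac{1693}{10080}\cdot\frac{15}{1088}=\frac{1693}{731136}>\frac1{432}>\frac1{21^2}.
\]

\medskip\noindent\emph{The upper bound for $\mu_2$.} We claim that $\|\Delta\psi\|_2\ge21\|\psi\|_2$ on a subspace of $H^2_0(D)$ of codimension one. For $\psi$ in that subspace,
\[
2\int_D\vartheta\,\pa_z\psi\le2\|\nabla\vartheta\|_2\|\psi\|_2\le\frac1{21}\big(\|\Delta\psi\|_2^2+\|\nabla\vartheta\|_2^2\big),
\]
and the min-max principle gives $\mu_2\le1/21$.

The claim follows if the clamped unit plate has at most one eigenvalue in $(0,441]$, counted with multiplicity. This is classical, the second eigenvalue being about $452$, and it can be checked by hand. The eigenvalues with angular frequency $m\ge0$ are the numbers $y=\gamma^4$, where $\gamma$ is a positive zero of $J_mI_{m+1}+J_{m+1}I_m$ \cite[Chapter V, \S6]{CH}. For $m=0$, each zero gives one eigenfunction. One has the expansion \cite{ABP}
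\[
(J_mI_{m+1}+J_{m+1}I_m)(\gamma)=2\sum_{j\ge0}\frac{(-1)^j(\gamma/2)^{2m+4j+1}}{j!\,(m+j)!\,(m+2j+1)!}.
\]
So these eigenvalues are the positive zeros of $f_m(y)=\sum_{j\ge0}(-1)^jc_jy^j$, where
\[
c_0=1,\qquad\frac{c_{j+1}}{c_j}=\frac1{16(j+1)(m+j+1)(m+2j+2)(m+2j+3)} .
\]
For $j\ge1$ this ratio is at most $1/1280$. On $[0,441]$ the series for $f_m'$ is therefore alternating with decreasing terms, and $f_m$ is strictly decreasing. In particular, $f_0$ has at most one zero there. For $m\ge2$ we have $f_m(441)\ge1-441/960>0$, while
\[
f_1(441)\ge1-\frac{441}{384}\Big(1-\frac{441}{2880}\Big(1-\frac{441}{10752}\Big)\Big)>0.02 .
\]
Hence no $f_m$ with $m\ge1$ vanishes on $[0,441]$, and the claim follows.

\end{document}
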